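\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\CH{{\rm CH}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\E{{\mathcal E}}
\def\q{{\mathbf q}}
\def\nr{\mathrm{nr}}
\def\an{\mathrm{an}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\title[Higher Chow groups and Bloch--Ogus differentials]{Higher Chow groups with finite coefficients and the higher Bloch--Ogus differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every differential of the Bloch--Ogus spectral sequence that is not zero for degree reasons has infinite image on some smooth complex projective variety of the given dimension. With rational coefficients the image has infinite dimension. We also determine exactly which powers of the Bott element can have infinite image on higher Chow groups with finite coefficients, over every algebraically closed field that is not algebraic over a finite field. In each dimension a single Kuga--Sato variety realizes all of these cases, for all coefficients prime to the characteristic.
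\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$, and let $M=\Z/m$ with $m$ invertible in $k$. Kok and Zhou \cite{KZ} proved that the kernel and cokernel of the higher cycle class map
\[
\CH^b(X,n;M)\to H^{2b-n}(X,M(b))
\]
are governed by Schreieder's refined unramified cohomology \cite{Sch23}. This map is injective for $b\leq n+1$ by the Beilinson--Lichtenbaum theorem \cite{GL,Vo}, and for $b\geq d$ by a theorem of Suslin \cite{Su}. It remains to understand how far it is from being injective when $n+2\leq b\leq d-1$.

The defect has a depth as well as a size. A primitive $m$-th root of unity defines the \emph{Bott element} $\beta\in\CH^1(k,2;M)$, and the cycle class map factors through the tower
\[
\CH^b(X,n;M)\xrightarrow{\beta}\CH^{b+1}(X,n+2;M)\xrightarrow{\beta}\CH^{b+2}(X,n+4;M)\xrightarrow{\beta}\cdots,
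\]
whose limit is \'etale cohomology. Classes that die after exactly $r-1$ steps correspond to the differential $d_r$ of the Bloch--Ogus spectral sequence \cite{BO}.

Building on work of Bloch and Esnault \cite{BE}, Schoen \cite{S02} discovered that $\CH^2(X)/\ell$ can be infinite. Further infinite families were found by Rosenschon--Srinivas \cite{RS}, Totaro \cite{To}, Scavia \cite{Sca}, Schreieder \cite{Sch25} and Alexandrou--Zhou \cite{AZ}. These families are exterior products in which one factor is a homologically trivial cycle of codimension two. They are therefore killed by $\beta$. This leaves open whether all the infinitude disappears at the first step of the tower, that is, whether the $E_3$-page is always finite. Our main result says that it persists for as long as the two injectivity theorems permit.

\begin{thm}[= Theorem \ref{thm-bott}]\label{intro-bott}
Let $k$ be an algebraically closed field that is not algebraic over a finite field, and let $d\geq3$. There is a smooth projective variety $X$ of dimension $d$ over $k$ with the following property. For every $m\geq2$ invertible in $k$ and all $b,n,s\geq0$ such that
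\begin{equation}\label{equ-range}
n+s+2\leq b\leq d-s-1,
\end{equation}
the subquotient $\ker(\beta^{s+1})/\ker(\beta^s)$ of $\CH^b(X,n;\Z/m)$ is infinite. If \eqref{equ-range} fails, then $\beta^s\cdot\CH^b(Y,n;\Z/m)$ is finite for every smooth projective $Y$ of dimension $d$.
\end{thm}

The theorem applies to $\overline\Q$ and to fields of positive characteristic, and $X$ does not depend on $m$. The simplest case beyond the reach of codimension two cycles is a fivefold for which $\beta\cdot\CH^3(X)/m$ is infinite.

Recall that the terms $E_2^{p,q}=H^p(X,\mathcal H^q)$ of the Bloch--Ogus spectral sequence vanish outside the triangle $0\leq p\leq q\leq d$. For $r\geq2$, the source and target of $d_r\colon E_r^{p,q}\to E_r^{p+r,q-r+1}$ both lie in this triangle exactly when
\begin{equation}\label{equ-triangle}
p\geq0\quad\text{and}\quad p+2r-1\leq q\leq d.
\end{equation}
We show that $E_r^{p,q}(X,\Z/m)$ is infinite in this whole range for the variety $X$ above (Theorem \ref{thm-refined}). For the differentials themselves we obtain the following.

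\begin{thm}[= Theorem \ref{thm-differentials}, for $k=\C$]\label{intro-diff}
Let $r\geq2$ and let $d,p,q$ satisfy \eqref{equ-triangle}. There is a smooth complex projective variety of dimension $d$ on which
\[
d_r\colon E_r^{p,q}\to E_r^{p+r,q-r+1}
\]
has infinite image with coefficients $\Z/m$ for every $m\geq2$, and has infinite-dimensional image with coefficients $\Q$.
\end{thm}

With rational coefficients, the closest earlier results known to us are Nori's examples of cycles lying deep in the Griffiths group \cite{No} and the infinite rank of generalized Heegner cycles \cite{BDLP}. They do not control divisibility, which is the main issue here.

The variety $X$ is a resolved fibre power of an elliptic surface. Our classes are transfers of symbols $(g)\cup\chi_1\cup\dots\cup\chi_h$, where $g$ is a function on a cover of the base and the $\chi_i$ come from an isogeny of the fibres. If $g$ ramifies only at suitable fibres with complex multiplication, the symbol extends up to the largest possible codimension (Section \ref{section-KS}). In Section \ref{section-symbols} we show that these symbols span an infinite group. Tate uniformization gives one non-zero symbol with $g$ unramified. A Frobenius argument shows that all such symbols would vanish if the group were finite.

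Several ideas come from earlier work. Complex multiplication cycles, and the use of the Chebotarev theorem to study them, are due to Schoen \cite{S86,S99}; see also Scavia--Suzuki \cite{SS}. Playing the Galois action against non-vanishing at the generic point is the idea of \cite{BE}. Detecting classes on Tate curves goes back to Gabber \cite[Appendix]{CT} and Schoen \cite{S00}. Here it replaces the $p$-adic Hodge theory of \cite{BE}, which is why all primes and all characteristics can be treated together. We obtain nothing over the algebraic closure of a finite field; see Remark \ref{rem-finite}.

\subsection{Notations and Conventions}
\begin{itemize}
\item The field $k$ is algebraically closed. The integer $m\geq 2$ and the prime $\ell$ are invertible in $k$, and $M\coloneqq\Z/m$. Varieties are integral.
\item We fix compatible primitive roots of unity $\zeta_m\in k$ and use them to drop Tate twists. The Kummer class of a function $g$ is denoted by $(g)$.
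\item Cohomology with finite coefficients is \'etale. Over $\C$ we also use singular cohomology with coefficients $\Z$ or $\Q$.
\item For a smooth variety $Y$, let $F_jY$ be the set of points of codimension at most $j$. Then $H^i(F_jY)$ is the direct limit of $H^i(U)$ over the open subsets $U\supset F_jY$. It is zero for $j<0$.
\item Analytic spaces are taken in the sense of Berkovich \cite{Be}.
\end{itemize}

\section{Refined Unramified Cohomology and the Bott Element}
In this section we translate both theorems into statements about the groups $H^i(F_jY)$. Throughout, $Y$ is a smooth variety over $k$ and $\Lambda$ is one of the coefficient groups above.

\subsection{The Bloch--Ogus Spectral Sequence}
The refined unramified cohomology of \cite{Sch23} is
\[
H^i_{j,\nr}(Y,\Lambda)\coloneqq\im\bigl(H^i(F_{j+1}Y,\Lambda)\to H^i(F_jY,\Lambda)\bigr).
\]
Put $E_1^{p,q}\coloneqq\bigoplus_{y\in Y^{(p)}}H^{q-p}(y,\Lambda)$. The Gysin sequences
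\[
\cdots\to E_1^{p,q}\xrightarrow{\iota_*}H^{p+q}(F_pY,\Lambda)\to H^{p+q}(F_{p-1}Y,\Lambda)\xrightarrow{\partial}E_1^{p,q+1}\to\cdots
\]
form an exact couple, whose spectral sequence is that of Bloch and Ogus; see \cite{Sch23} or \cite[Section 2.1]{KZ}.

\begin{define}
Let $I_r^{p,q}(Y,\Lambda)\subset H^{p+q}(F_pY,\Lambda)$ be the subgroup of classes that vanish on $F_{p-1}Y$ and lift to $F_{p+r-1}Y$.
\end{define}

\begin{lem}\label{lem-couple}
The group $E_r^{p,q}$ surjects onto $I_r^{p,q}$, and $d_r(E_r^{p,q})\cong I_r^{p,q}/I_{r+1}^{p,q}$. If $q-p\leq2r$, then $I_{r+1}^{p,q}$ lies in the image of $H^{p+q}(Y,\Lambda)$.
\end{lem}
\begin{proof}
The group of elements of $E_1^{p,q}$ that survive to page $r$ is $\iota_*^{-1}(I_r^{p,q})$. It surjects onto $I_r^{p,q}$ by the Gysin sequence, and all boundaries lie in $\ker(\iota_*)$. This gives the first two claims. By semipurity, $H^i(Y,\Lambda)\to H^i(F_jY,\Lambda)$ is onto for $i\leq2j$, which gives the last.
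\end{proof}

\subsection{Higher Chow Groups}
We need the exact sequence of \cite[Theorem 1.1]{KZ} together with its compatibility with $\beta$.

\begin{prop}\label{prop-KZ}
There are exact sequences
\[
H^{2b-n-1}(Y,M)\to H^{2b-n-1}_{b-n-2,\nr}(Y,M)\xrightarrow{\theta}\CH^b(Y,n;M)\to H^{2b-n}(Y,M)
\]
such that $\beta\circ\theta=\theta\circ\mathrm{restr.}$, where $\mathrm{restr.}\colon H^i_{j,\nr}\to H^i_{j-1,\nr}$ is the restriction.
\end{prop}
\begin{proof}
Let $R$ be the derived pushforward of $M$ from the \'etale to the Zariski site of $Y$. By \cite{GL,Vo} we have $\CH^b(Y,n;M)\cong\mathbb H^{2b-n}(Y,\tau^{\leq b}R)$. Since $\beta$ has \'etale class $\zeta_m$, multiplication by $\beta$ is induced by $\tau^{\leq b}R\to\tau^{\leq b+1}R$. Alexandrou and Schreieder \cite{AS}, proving a conjecture of \cite{KZ}, showed that restriction to $F_jY$ identifies $\mathbb H^i(Y,\tau^{\geq i-j}R)$ with $H^i_{j,\nr}(Y,M)$. The claim now follows from the morphism between the triangles $\tau^{\leq b}R\to R\to\tau^{\geq b+1}R$ for $b$ and $b+1$.
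\end{proof}

\subsection{Change of Coefficients and of Ground Field}
\begin{lem}\label{lem-change}
\begin{itemize}
\item[(i)] If $F\supset k$ is a field and $\ell\mid m$, then the inclusion $\Z/\ell\hookrightarrow M$ induces an injection $H^i(F,\Z/\ell)\to H^i(F,M)$.
\item[(ii)] Let $k'\supset k$ be algebraically closed and let $\alpha\in H^i(F_pY,M)$. If $\alpha_{k'}$ vanishes, then so does $\alpha$. If $\alpha_{k'}$ lifts to $F_jY_{k'}$, then $\alpha$ lifts to $F_jY$.
\item[(iii)] If $\alpha\in H^i(Y,M)$ vanishes at the generic point, then its pullback to every field-valued point of $Y$ vanishes.
\end{itemize}
\end{lem}
\begin{proof}
By the norm residue theorem \cite{Vo}, the reduction $H^{i-1}(F,\Z/m)\to H^{i-1}(F,\Z/(m/\ell))$ is onto. This gives (i). For (ii), spread out the open subsets and classes involved over $Y\times T$ for some $k$-variety $T$, and restrict to a general point of $T(k)$. In (iii) the class is Zariski locally trivial by \cite{BO}.
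\end{proof}

\section{A Kuga--Sato Variety over a Tate Curve}\label{section-KS}
In this section we construct $X$ and the classes on it. Here and in Section \ref{section-symbols}, $k$ is the algebraic closure of a global field. We fix a non-trivial non-archimedean absolute value on $k$, with completion $\hat k$.

\subsection{Construction}\label{subsection-construction}
Fix $0<\rho'<\rho<1$. If $k$ has characteristic zero and residue characteristic $p_0$, we also require $\rho\leq|p_0|^2$. Then the series $(1+T)^{1/\ell}$ converges on $|T|<\rho$ for \emph{every} prime $\ell$ invertible in $k$.

Let $\E_0\to\P^1$ be a general pencil of plane cubics, with a base point as zero section. Its total space is smooth. It has singular fibres, and they are all of type $I_1$. Choose a coordinate $z$ on $\P^1$ for which the fibre at $\infty$ is smooth, and a point $z_0\in k$ whose fibre is smooth with $|j(z_0)|>1$.

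Near $z_0$ the Tate parameter $\q(z)$ attached to $j(z)$ is an analytic function; see \cite[Chapter V]{Si}. The isomorphisms between $\E_0$ and the Tate curve with parameter $\q(z)$ form an \'etale double cover, which splits near $z_0$. Hence there is a closed disc $\Delta$ around $z_0$ such that
\[
\E_0^{\an}|_\Delta\cong\G_m/\q(z)^{\Z}\quad\text{and}\quad|\q(z)/\q(z_0)-1|<\rho\ \text{ on }\Delta.
\]
In particular $\q(z)$ has an $\ell$-th root on $\Delta$. So $\E_0[\ell]$ is constant over $\Delta$ for every $\ell$.

Let $B$ be an elliptic curve over $k$ with $|j(B)|>1$. Write $B^{\an}=\G_m/\q_B^{\Z}$, with coordinate $u$. Consider the open subsets
\[
D\coloneqq\{|u-1|<\rho\},\qquad V\coloneqq B^{\an}\setminus\{|u-1|\leq\rho'\}.
\]
The Weierstrass function $x\colon B\to\P^1$ is separable of degree two, and it is bounded on $V$. Put $f\coloneqq z_0+\varepsilon x$. We take $\varepsilon\in k^*$ so small that $f(V)$ and all finite branch values of $f$ lie in $\Delta$. Then $f$ is \'etale over the singular values of $\E_0$. Therefore
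\[
\E\coloneqq\E_0\times_{\P^1,f}B\to B
\]
is again an elliptic surface with smooth total space whose singular fibres are of type $I_1$. Let $B^\circ\subset B$ be the locus of smooth fibres. We write $E$ for the elliptic curve $\E|_{B^\circ}$ and $E^h$ for its $h$-fold fibre power over $B^\circ$.

\begin{define}\label{def-X}
For $d\geq3$, let $X_d\to B$ be the canonical desingularization of the $(d-1)$-fold fibre power of $\E\to B$; see \cite[Lemmes 5.4, 5.5]{De} and \cite[Section 2]{Sl}.
\end{define}

This desingularization exists in every characteristic. We only use that $X_d$ is smooth and projective and restricts to $E^{d-1}$ over $B^\circ$. None of the choices depends on $\ell$.

\subsection{Level Structures and Special Points}
We now fix $\ell$. Until the end of Section \ref{section-symbols}, coefficients are $\Z/\ell$.

\begin{lem}\label{lem-monodromy}
The monodromy group of $E[\ell]$ on $B^\circ$ is $\mathrm{SL}_2(\F_\ell)$.
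\end{lem}
\begin{proof}
At each singular fibre, inertia acts by a non-trivial transvection whose only stable line is $\mu_\ell$. Suppose some line were stable under the whole group. The quotient by this line would be semistable, with a fibre $I_\ell$ in place of each fibre $I_1$. An isogeny of invertible degree induces an isomorphism of Hodge bundles, so it preserves the degree of the discriminant. This is a contradiction. Hence the group contains two transvections with different axes, and these generate $\mathrm{SL}_2(\F_\ell)$.
\end{proof}

Let $C^\circ\to B^\circ$ be the finite \'etale cover parametrizing non-zero linear forms $\lambda\colon E[\ell]\to\Z/\ell$. It is connected by Lemma \ref{lem-monodromy}. Let $\pi\colon C\to B$ be its extension to smooth projective curves.

Multiplication by $\ell$ on $E$ is a torsor under $E[\ell]$. Denote its class by $\kappa\in H^1(E,E[\ell])$, and put
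\[
\chi\coloneqq\lambda_*\kappa\in H^1(E\times_{B^\circ}C^\circ).
\]
We write $\chi_i$ for the pullback of $\chi$ from the $i$-th factor of a fibre power.

\begin{define}
A point $c\in C^\circ(k)$ is \emph{special} if $\chi_1\cup\chi_2\in H^2(E_c\times E_c)$ is the class of a divisor. Let $G\subset k(C)^*/\ell$ be the subgroup of those $g$ for which $\ord_c(g)\equiv0\bmod\ell$ at every point $c\in C(k)$ that is not special.
\end{define}

In particular $G$ contains the group $H^1(C)$ of unramified classes.

\begin{lem}\label{lem-special}
Let $c\in C^\circ(k)$. Suppose that $E_c$ has an endomorphism $\nu$ whose kernel and image on $E_c[\ell]$ both equal $\ker(\lambda)$. Then $c$ is special.
\end{lem}
\begin{proof}
Identify $H^1(E_c)\otimes H^1(E_c)$ with the space of bilinear forms on $E_c[\ell]$. The pullback of the normalized Poincar\'e bundle by $\mathrm{id}\times\nu$ has class $(P,Q)\mapsto\pm e(P,\nu Q)$, where $e$ is the Weil pairing. This form is non-zero, and it vanishes if $P$ or $Q$ lies in $\ker(\lambda)$. So it is a non-zero multiple of $\lambda\otimes\lambda=\chi_1\cup\chi_2$.
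\end{proof}

\subsection{Extending the Symbols}
For $h\geq1$ we define a homomorphism
\[
a_h\colon G\to H^{h+1}(k(E^h)),\qquad g\mapsto\pi_*\bigl((g)\cup\chi_1\cup\dots\cup\chi_h\bigr).
\]
Let $X=X_d$, let $r\geq2$, and suppose that $p,q$ satisfy \eqref{equ-triangle}. Put $h\coloneqq q-p-1$, so that
\[
2(r-1)\leq h\leq d-1-p.
\]
Let $F\coloneqq k(E^{d-1-p})$. The projection from $E^{d-1}$ to its first $d-1-p$ factors has generic fibre $E_F^p$, and this fibre is contained in $F_pX$. Restricting to it and pushing forward gives, for any finite coefficients, a map
\[
\mathrm{tr}\colon H^{p+q}(F_pX)\to H^{p+q}(E_F^p)\to H^{h+1}(F).
\]

\begin{prop}\label{prop-extension}
For every $g\in G$ there is a class $\alpha\in I_r^{p,q}(X,\Z/\ell)$ such that $\mathrm{tr}(\alpha)$ is the image of $a_h(g)$ in $H^{h+1}(F)$.
\end{prop}
\begin{proof}
Let $S\subset B^\circ$ be the image of the finite set of points at which $(g)$ ramifies, and let $X_S$ be the union of the fibres over $S$.

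We first extend the symbol across the singular fibres. The class $(g)$ lies in $H^1(C\setminus\pi^{-1}S)$. Since $C\setminus C^\circ$ is a finite set of $k$-points, it lifts to cohomology with coefficients $\jmath_!\Z/\ell$. Here and below, $\jmath$ denotes the inclusion of the part lying over $B^\circ$. Pull this lift back to $(X\setminus X_S)\times_BC$. Cohomology with coefficients $\jmath_!\Z/\ell$ is a module over the cohomology of the open part, so we may multiply by $\chi_1\cup\dots\cup\chi_h$. We then apply the trace
\[
\pi_*\jmath_!\Z/\ell=\jmath_!\pi_*\Z/\ell\to\jmath_!\Z/\ell\to\Z/\ell.
\]
This gives a class $\alpha_0\in H^{h+1}(X\setminus X_S)$. On the generic fibre of $X\to B$ it equals $\pi_*((g)\cup\chi_1\cup\dots\cup\chi_h)$.

The residue of $\alpha_0$ along the fibre over $y\in S$ is
\[
\pm\sum_{\pi(c)=y}\ord_c(g)\,(\chi_1\cup\dots\cup\chi_h)|_c.
\]
Only special points $c$ contribute. For each of them, $\chi_1\cup\chi_2$ is supported on a curve $D_c\subset E_c^2$. Group the first $2(r-1)$ factors in pairs. We see that the summand for $c$ is supported on
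\[
Z_c\coloneqq D_c^{r-1}\times E_c^{d+1-2r}\subset X_y.
\]
Let $Z_0$ be the union of the $Z_c$. By the Gysin sequence for the smooth divisor $X_S\setminus Z_0$, the class $\alpha_0$ extends to $X\setminus Z_0$.

Let $Z\subset X$ be the closure of the locus in $E^{d-1}$ where the last $p$ coordinates vanish. Let $[Z]\in H^{2p}_Z(X)$ be its class. By excision,
\[
\alpha_0\cup[Z]\in H^{p+q}_{Z\setminus Z_0}(X\setminus Z_0)=H^{p+q}_{Z\setminus Z_0}\bigl(X\setminus(Z\cap Z_0)\bigr).
\]
The conditions defining $Z$ and $Z_c$ involve disjoint sets of coordinates. Hence $Z\cap Z_0$ has codimension at least $p+r$ in $X$, and we obtain a class in $H^{p+q}(F_{p+r-1}X)$. It vanishes off $Z$, and therefore on $F_{p-1}X$. Let $\alpha$ be its restriction to $F_pX$. On $E_F^p$ it is the product of the pullback of $a_h(g)$ with the class of the origin. This gives the formula for $\mathrm{tr}(\alpha)$.
\end{proof}

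\section{The Symbols Span an Infinite Group}\label{section-symbols}
In this section we prove the following result, which is the heart of the paper.

\begin{thm}\label{thm-symbols}
For every prime $\ell$ invertible in $k$ and every $h\geq1$, the group $a_h(G)$ is infinite.
\end{thm}

It follows at once from Propositions \ref{prop-nonzero} and \ref{prop-frobenius}.

\subsection{One Non-zero Symbol}
\begin{prop}\label{prop-nonzero}
There is a class $g_0\in H^1(C)$ with $a_h(g_0)\neq0$.
\end{prop}
\begin{proof}
\emph{$\bullet$ Construction of $g_0$.} Since $f(V)\subset\Delta$, the curve $E$ is a Tate curve over $V$, and its $\ell$-torsion is constant there. Thus $\pi^{-1}(V)$ is a disjoint union of copies $V_\lambda$ of $V$, indexed by the non-zero linear forms $\lambda$. Choose one form $\lambda_0$ that is non-zero on $\mu_\ell\subset E[\ell]$.

Consider the $\mu_\ell$-torsor
\[
\G_m/(\q_B^{1/\ell})^{\Z}\to\G_m/\q_B^{\Z}=B^{\an},\qquad w\mapsto w^\ell.
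\]
It is trivial over $D$ by the choice of $\rho$. The set $B^{\an}\setminus D$ is compact and contained in $V$. Let $T$ be its copy in $V_{\lambda_0}$. Then $C^{\an}$ is covered by the open sets $V_{\lambda_0}$ and $C^{\an}\setminus T$. Their intersection is a copy of $V\cap D$.

We may therefore glue the above torsor on $V_{\lambda_0}$ to the trivial torsor on $C^{\an}\setminus T$. The result is algebraic by GAGA \cite[Section 3.4]{Be}. It defines a class
\[
g_0\in H^1(C_{\hat k})=H^1(C),
\]
which is trivial on $V_\lambda$ for all $\lambda\neq\lambda_0$.

\emph{$\bullet$ Evaluation of the symbol.} The group $|\hat k^*|=|k^*|$ is countable and divisible. Choose positive real numbers $\varrho_0,\dots,\varrho_h$ that are multiplicatively independent modulo this group. Let $\Omega$ be the completion of $\hat k(u_0,\dots,u_h)$ for the Gauss norm with $|u_i|=\varrho_i$. Then $|\Omega^*|/\ell$ has basis $\varrho_0,\dots,\varrho_h$.

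The point $[u_0]\in B(\Omega)$ lies in $V$, so the fibre of $E$ over it is a Tate curve over $\Omega$. The points $[u_1],\dots,[u_h]$ of this fibre give a point $y\in E^h(\Omega)$. The point $[u_i^{1/\ell}]$ divides $[u_i]$ by $\ell$. Hence $\kappa([u_i])$ is the image of $(u_i)$ under $\mu_\ell\subset E[\ell]$.

The fibre of $\pi$ over $[u_0]$ consists of one $\Omega$-point on each sheet $V_\lambda$. At this point $\chi_i$ takes the value $\lambda(\zeta_\ell)(u_i)$. The class $g_0$ takes the value $(u_0)$ if $\lambda=\lambda_0$, and zero otherwise. Since $g_0$ is unramified, the formula defining $a_h(g_0)$ gives a class on the smooth variety $E^h$. Its pullback to $y$ is
\[
\lambda_0(\zeta_\ell)^h\,(u_0)\cup(u_1)\cup\dots\cup(u_h)\in H^{h+1}(\Omega).
\]

The absolute value induces a homomorphism
\[
K^M_{h+1}(\Omega)/\ell\to\textstyle\bigwedge^{h+1}(|\Omega^*|/\ell),
\]
because for $v\neq0,1$ two of the numbers $1$, $|v|$, $|1-v|$ coincide. It sends $\{u_0,\dots,u_h\}$ to a generator. By the norm residue theorem \cite{Vo}, the pullback to $y$ is therefore non-zero. Lemma \ref{lem-change}(iii) now gives $a_h(g_0)\neq0$.
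\end{proof}

\subsection{The Frobenius Argument}
\begin{prop}\label{prop-frobenius}
If $a_h(G)$ is finite, then $a_h$ vanishes on $H^1(C)$.
\end{prop}
\begin{proof}
Let $J$ be the Jacobian of $C$. We identify $H^1(C)$ with $J[\ell]$ by $g\mapsto[\frac1\ell\mathrm{div}(g)]$. Suppose that $a_h(G)$ is finite and that $N\coloneqq\ker(a_h)\cap J[\ell]$ is a proper subgroup of $J[\ell]$. Choose a non-zero linear form $\psi\colon J[\ell]\to\Z/\ell$ that vanishes on $N$.

Let $K\subset k$ be a global field over which $\E\to B$, the cover $C$, the points of $J[\ell]$, the root $\zeta_\ell$ and a point $o\in C(k)$ are defined. The group $\Gamma\coloneqq\mathrm{Aut}(k/K)$ preserves the set of special points. So it acts on $G$, and $a_h$ is equivariant. Every element of $G$ has open stabilizer. After enlarging $K$, we may thus assume that $\Gamma$ acts trivially on the finite group $a_h(G)$. This means that
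\begin{equation}\label{equ-trivial}
a_h(\sigma(g)/g)=0\quad\text{for all }\sigma\in\Gamma\text{ and }g\in G.
\end{equation}
We will find $\sigma$ and $g$ violating \eqref{equ-trivial}.

\emph{$\bullet$ Two covers of $C$.} Multiplication by $\ell$ on $J$ is a torsor under $J[\ell]$. Push it out by $\psi$ and pull it back along $c\mapsto[c-o]$. This gives an \'etale $\Z/\ell$-cover $C'\to C$ over $K$. It is geometrically connected because $\psi\neq0$.

Let $C''\to C^\circ$ be the cover parametrizing points $P\in E[\ell]$ with $\lambda(P)=1$. It is a torsor under $\ker(\lambda)$, which the Weil pairing identifies with $\Z/\ell$. Above each singular value of $\E$ there is a point of $C$ where $\lambda$ vanishes on $\mu_\ell$. The local transvection fixes this $\lambda$ and permutes $\lambda^{-1}(1)$ transitively. So $C''$ is totally ramified at that point. It follows that $C'\times_CC''$ is a geometrically connected $(\Z/\ell)^2$-cover of $C^\circ$.

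\emph{$\bullet$ Two special points.} The map $j\colon C\to\P^1$ is separable. Indeed, $\pi$ and $f$ are separable, and the $j$-invariant of $\E_0$ has a simple pole. By spreading out, we find a finite place $\mathfrak p\nmid\ell$ of $K$ and a smooth model $\mathcal U$, over its local ring, of a dense open subset of $C^\circ$, with the following properties:
\begin{itemize}
\item[(a)] $E$ and $\lambda$ extend over $\mathcal U$;
\item[(b)] $j\colon\mathcal U\to\mathbb A^1$ is \'etale, and $j(j-1728)$ is a unit;
\item[(c)] $C'\times_CC''$ extends to an \'etale $(\Z/\ell)^2$-cover of $\mathcal U$ whose special fibre is non-empty and geometrically connected.
\end{itemize}
The special fibre of $\mathcal U$ has only finitely many supersingular points. Let $\F$ be a sufficiently large finite extension of the residue field of $\mathfrak p$. By the Chebotarev theorem for curves over finite fields, there are points $\bar c_0,\bar c_1\in\mathcal U(\F)$ with ordinary fibres such that the Frobenius element of $\bar c_i$ is $(i,1)\in(\Z/\ell)^2$.

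Let $L$ be the unramified extension of $K_{\mathfrak p}$ with residue field $\F$. The curve $E_{\bar c_i}$ lifts, together with its Frobenius endomorphism, to an elliptic curve $\mathcal A_i$ over $\mathcal O_L$. In characteristic zero we take the canonical lift \cite[Chapter V, Section 3]{Me}. In positive characteristic we take the constant lift. In both cases $j(\mathcal A_i)$ is algebraic over the prime field.

By (b) and Hensel's lemma, $\bar c_i$ lifts to a point $c_i\in\mathcal U(\mathcal O_L)$ with $j(c_i)=j(\mathcal A_i)$. By (b) again, the scheme of isomorphisms between $E_{c_i}$ and $\mathcal A_i$ is finite \'etale over $\mathcal O_L$. It has an $\F$-point, so $E_{c_i}\cong\mathcal A_i$. Let $\varphi_i\in\mathrm{End}(E_{c_i})$ be the resulting lift of Frobenius.

Embed $k$ into an algebraic closure $\overline L$ of $L$ over $K$. Since $j(c_i)\in k$, we have $c_i\in C^\circ(k)$. On $E_{c_i}[\ell]$ the endomorphism $\varphi_i$ acts as the Frobenius of $\F$. This action fixes $\lambda$, and it has determinant one because $\zeta_\ell\in\F$. It is non-trivial because the second coordinate of $(i,1)$ is non-zero. So the kernel and image of $\varphi_i-1$ on $E_{c_i}[\ell]$ both equal $\ker(\lambda)$. By Lemma \ref{lem-special}, the points $c_0$ and $c_1$ are special.

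\emph{$\bullet$ The contradiction.} Let $\sigma\in\Gamma$ be the restriction of a Frobenius element of $\mathrm{Aut}(\overline L/L)$. It fixes $c_0$ and $c_1$. Choose $y_i\in J(k)$ with $\ell y_i=[c_i-o]$. Then $\psi(\sigma y_i-y_i)$ is the element by which $\sigma$ acts on the fibre of $C'$ over $c_i$. By the choice of $\bar c_i$, it equals $i$.

Let $W$ be a divisor representing $y_1-y_0$. Choose a function $g$ with
\[
\mathrm{div}(g)=\ell W-c_1+c_0.
\]
Then $g\in G$, and $\mathrm{div}(\sigma(g)/g)=\ell(\sigma W-W)$. Hence $\sigma(g)/g$ lies in $H^1(C)=J[\ell]$, and
\[
\psi(\sigma(g)/g)=\psi(\sigma y_1-y_1)-\psi(\sigma y_0-y_0)=1.
\]
But \eqref{equ-trivial} says that $\sigma(g)/g\in N$, on which $\psi$ vanishes.
\end{proof}

\section{Higher Chow Groups and Higher Differentials}
In this section we deduce the main results. Let $k$ be any algebraically closed field that is not algebraic over a finite field. It contains the algebraic closure $k_0$ of a global field. We write $X_d$ both for the $k_0$-variety of Definition \ref{def-X} and for its base change to $k$.

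\subsection{Powers of the Bott Element}
\begin{thm}\label{thm-refined}
Let $r\geq2$ and let $d,p,q$ satisfy \eqref{equ-triangle}. For every $m\geq2$ invertible in $k$, the groups $I_r^{p,q}(X_d,\Z/m)$ and $E_r^{p,q}(X_d,\Z/m)$ are infinite.
\end{thm}
\begin{proof}
By Lemma \ref{lem-couple} it suffices to treat $I_r^{p,q}$. By Lemma \ref{lem-change}(ii) we may assume $k=k_0$. Choose a prime $\ell\mid m$, and let $h$ and $F$ be as in Proposition \ref{prop-extension}. Consider the maps
\[
H^{h+1}(k(E^h),\Z/\ell)\to H^{h+1}(F,\Z/\ell)\to H^{h+1}(F,\Z/m).
\]
The first is injective, because $F$ is the function field of a smooth variety over $k(E^h)$ with a rational point. The second is injective by Lemma \ref{lem-change}(i). Push the classes of Proposition \ref{prop-extension} forward along $\Z/\ell\hookrightarrow\Z/m$. We find that $\mathrm{tr}(I_r^{p,q}(X_d,\Z/m))$ contains a copy of $a_h(G)$. This group is infinite by Theorem \ref{thm-symbols}.
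\end{proof}

\begin{thm}\label{thm-bott}
Let $d\geq3$ and $b,n,s\geq0$. If $n+s+2\leq b\leq d-s-1$, then the subquotient $\ker(\beta^{s+1})/\ker(\beta^s)$ of $\CH^b(X_d,n;\Z/m)$ is infinite for every $m\geq2$ invertible in $k$. Otherwise $\beta^s\cdot\CH^b(Y,n;\Z/m)$ is finite for every smooth projective variety $Y$ of dimension $d$.
\end{thm}
\begin{proof}
Suppose that the inequalities hold. Put
\[
r\coloneqq s+2,\qquad p\coloneqq b-n-s-2,\qquad q\coloneqq b+s+1.
\]
These numbers satisfy \eqref{equ-triangle}. Moreover $p+q=2b-n-1$ and $p+r-2=b-n-2$. Hence every $\alpha\in I_r^{p,q}(X_d,M)$ is the restriction of a class
\[
\tilde\alpha\in H^{2b-n-1}_{b-n-2,\nr}(X_d,M).
\]
By Proposition \ref{prop-KZ} we have $\beta^s\theta(\tilde\alpha)=\theta(\alpha)$. We also have $\beta^{s+1}\theta(\tilde\alpha)=0$, since $\alpha$ vanishes on $F_{p-1}X_d$. The map $\theta$ has finite kernel. So by Theorem \ref{thm-refined} the classes $\theta(\alpha)$ form an infinite group. This proves the first claim.

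If the inequalities fail, then $b+s\leq(n+2s)+1$ or $b+s\geq d$. In either case $\CH^{b+s}(Y,n+2s;M)$ injects into \'etale cohomology, which is finite.
\end{proof}

\subsection{Products with a Tate Curve}
To reach every differential, we must also ensure that our classes do not extend too far. The next lemma does this. It is a variant of the arguments of Gabber \cite[Appendix]{CT} and Schoen \cite{S00}.

Let $k_1\coloneqq\overline{k_0(t)}$, embedded in an algebraic closure of $k_0((t))$. Let $A$ be an elliptic curve over $k_1$ with $j(A)=1/t$. Tate uniformization singles out a subgroup $\mu_m\subset A[m]$.

\begin{lem}\label{lem-product}
Let $\eta\in H^1(A,M)=\mathrm{Hom}(A[m],M)$ be a class that maps $\mu_m$ onto $M$. Let $Y$ be a smooth $k_0$-variety and let $\alpha\in H^i(F_0Y,M)$. If $\alpha\times\eta^{\times e}$ lifts to $F_j(Y_{k_1}\times A^e)$, then $\alpha$ lifts to $F_jY$.
\end{lem}
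\begin{proof}
The lift is defined over a finite extension of $k_0(t)$, whose completion we write as $k_0((\varpi))$. We may assume that $A$ is a Tate curve over this completion and that $A[m]$ is rational. Put $\Omega\coloneqq k_0(u_1,\dots,u_e)((\varpi))$. The point $([u_1],\dots,[u_e])\in A^e(\Omega)$ reduces to the generic point of $\G_m^e$. It therefore lies over the generic point of $A^e$.

As in Proposition \ref{prop-nonzero}, the pullback of $\eta$ to $[u_\nu]$ is a unit multiple of $(u_\nu)$. It follows that
\begin{equation}\label{equ-product}
\alpha\cup(u_1)\cup\dots\cup(u_e)\cup(\varpi)
\end{equation}
lifts to $F_jY_\Omega$.

Let $\mathcal O\supset k_0$ be a discrete valuation ring with fraction field $L$ and residue field $L_0$. The closure in $Y_{\mathcal O}$ of a closed subset of $Y_L$ of codimension greater than $j$ meets $Y_{L_0}$ in codimension greater than $j$. So the Gysin sequence gives residue maps
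\[
H^*(F_jY_L,M)\to H^{*-1}(F_jY_{L_0},M),
\]
compatible with restriction in $j$. Apply these successively for $\varpi,u_e,\dots,u_1$. The class \eqref{equ-product} is sent to $\pm\alpha$, which therefore lifts to $F_jY$.
\end{proof}

\subsection{The Differentials}
\begin{thm}\label{thm-differentials}
Let $r\geq2$ and let $d,p,q$ satisfy \eqref{equ-triangle}. Assume that $q-p\leq2r$ or that $k\neq k_0$. Then there is a smooth projective $k$-variety $Y$ of dimension $d$ such that $d_r(E_r^{p,q}(Y,\Z/m))$ is infinite for every $m\geq2$ invertible in $k$. If $k=\C$, we can arrange that $d_r(E_r^{p,q}(Y,\Q))$ has infinite dimension as well.
\end{thm}
\begin{proof}
\emph{$\bullet$ Reduction to $p=0$ and $q=d$.} Let $Y'$ have dimension $q-p$, and put $Y\coloneqq Y'\times\P^{d-q+p}$. The projective bundle formula for the $E_2$-terms (cf.\ \cite{Ro}) is given by flat pullbacks and proper pushforwards. It is therefore compatible with the differentials. Since $d-q+p\geq p$, the differential $d_r$ on $E_r^{0,q-p}(Y')$ is a direct summand of $d_r$ on $E_r^{p,q}(Y)$. So we may assume $p=0$ and $q=d$. By Lemma \ref{lem-couple}, we have to study $I_r^{0,d}/I_{r+1}^{0,d}$.

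\emph{$\bullet$ Finite coefficients.} If $d\leq2r$, take $Y=X_d$. Then $I_r^{0,d}$ is infinite by Theorem \ref{thm-refined}, and $I_{r+1}^{0,d}$ is finite by Lemma \ref{lem-couple}.

If $k\neq k_0$, choose an embedding $k_1\subset k$ over $k_0$. Put $i\coloneqq2r-1$, $e\coloneqq d-i$ and $Y\coloneqq X_i\times A^e$. Let $\eta$ be as in Lemma \ref{lem-product}. By that lemma and Lemma \ref{lem-change}(ii), the map $\alpha\mapsto\alpha\times\eta^{\times e}$ induces an injection
\begin{equation}\label{equ-injection}
(I_r^{0,i}/I_{r+1}^{0,i})(X_{i},M)\hookrightarrow(I_r^{0,d}/I_{r+1}^{0,d})(Y,M),
\end{equation}
where the left side is formed over $k_0$. The left side is infinite by the first case.

\emph{$\bullet$ Rational coefficients.} Let $k=\C$ and $k_0=\overline\Q$, and keep $Y=X_i\times A^e$. In the groups $H^*(F_jX_i)$ below, the limit runs over open subsets defined over $\overline\Q$. Fix a prime $\ell$.

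By the Gysin sequence, $H^{2r}(F_{r-1}X_i,\Z)$ is an extension of a subgroup of the torsion-free group $\bigoplus_{y\in X_i^{(r)}}H^1(y,\Z)$ by a quotient of $H^{2r}(X_i,\Z)$. So its $\ell$-torsion is finite. The Bockstein sequence then shows that
\[
I_r^{0,i}(X_i,\Z)\to I_r^{0,i}(X_i,\Z/\ell)
\]
has finite cokernel. In particular its image is infinite.

By Lemma \ref{lem-change}(i), we may view $H^i(F_0X_i,\Z/\ell)$ as a subgroup of $H^i(F_0X_i,\Q_\ell/\Z_\ell)$. Let $\Phi$ be its intersection with the image of $H^i(X_i,\Q_\ell/\Z_\ell)$. This is a finite group. We can thus choose $\alpha_1,\alpha_2,\ldots\in I_r^{0,i}(X_i,\Z)$ whose reductions modulo $\ell$ are linearly independent modulo $\Phi$. Choose also $\eta\in H^1(A,\Z)$ whose reduction is non-zero on $\mu_\ell$.

We claim that the classes $\alpha_\nu\times\eta^{\times e}$ are linearly independent in $(I_r^{0,d}/I_{r+1}^{0,d})(Y,\Q)$. If not, then $\ell^v\alpha\times\eta^{\times e}$ lifts integrally to $F_rY$ for some $v\geq0$ and some integral combination $\alpha$ of the $\alpha_\nu$ whose coefficients are not all divisible by $\ell$. Apply \eqref{equ-injection} with $m=\ell^{v+1}$, and then Lemma \ref{lem-couple}. We find that $\ell^v\alpha$ modulo $\ell^{v+1}$ comes from $H^i(X_i,\Z/\ell^{v+1})$. So the reduction of $\alpha$ modulo $\ell$ lies in $\Phi$, which is a contradiction.
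\end{proof}

\begin{rem}\label{rem-finite}
Two cases are not covered. First, over $k_0$ we treat only the differentials with $q-p\in\{2r-1,2r\}$, because Lemma \ref{lem-product} needs a transcendental parameter. Theorems \ref{thm-refined} and \ref{thm-bott} have no such restriction. Second, the algebraic closure of a finite field carries no non-trivial valuation, so the proof of Proposition \ref{prop-nonzero} has no analogue there. The answer over such a field may well be different. Scavia and Suzuki \cite{SS} show that for $\ell>3$ the third unramified cohomology of the cube of the Fermat cubic vanishes there, although for $\ell>5$ it is infinite in characteristic zero.
\end{rem}

\end{document}
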